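# Entropy of Littlewood–Richardson measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Choose an isotypic component of a large representation with probability proportional to its dimension. Vershik and Kerov conjectured, and Bufetov proved, that for the regular representation of $S_n$ the logarithm of this probability, divided by $\sqrt n$, converges to a constant. We solve the same problem for outer products of representations of symmetric groups and for tensor products of representations of $U(N)$, and we compute the constant. The two factors may have any nontrivial limit shapes that are not both rectangles. For two rectangles the formula can fail. As a consequence we determine typical Littlewood–Richardson coefficients up to a factor $e^{o(\sqrt n)}$, respectively $e^{o(N)}$, and likewise typical Kostka numbers.

## 1. Introduction

### 1.1. Overview

A finite-dimensional representation $V$ of a compact group defines a probability measure on the irreducible representations,
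$$\mathbb P(\nu)=\frac{\operatorname{mult}_V(\nu)\,\dim\nu}{\dim V}.$$
For the regular representation of $S_n$ this is the Plancherel measure. In 1985 Vershik and Kerov [VK85] showed that $-\log\mathbb P(\nu)$ is typically of order $\sqrt n$. They conjectured that the ratio converges in probability to a constant, the entropy of the Plancherel measure. Bufetov [Bu12] proved this, and Mkrtchyan [Mk14] proved Olshanski's version of the conjecture for $(\mathbb C^d)^{\otimes n}$. Both proofs need a product formula for $\mathbb P(\nu)$ and a determinantal point process.

Neither tool is available for a general tensor product, whose multiplicities are the Littlewood–Richardson coefficients $c^\nu_{\lambda\mu}$. Since dimensions are explicit, the Vershik–Kerov problem here asks for the size of a typical coefficient. For $U(N)$, counting the possible $\nu$ shows that $-\log\mathbb P(\nu)$ is typically $O(N)$. To our knowledge the existence of a limit was open. We find the limit in terms of the function
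$$h(p)=\frac{2}{\pi^2}\sum_{r\ge1}\frac{\sin^2(\pi rp)}{r^2}\,\log(2\pi r),\qquad 0\le p\le1 .$$

**Sample Theorem** (Corollary 3.1). *Let $\lambda,\mu$ be highest weights of $U(N)$ with entries $O(N)$. Suppose that they have nontrivial limit shapes which are not both rectangles. Then the random component $\nu$ of $V_\lambda\otimes V_\mu$ satisfies, with probability tending to one,*
$$c^\nu_{\lambda\mu}=\frac{\dim\lambda\,\dim\mu}{\dim\nu}\exp\Big(-N\int h(\rho(t))\,dt+o(N)\Big),$$
*where $\rho$ is the limiting density of the points $(\nu_i-i)/N$.*

Our starting point is the method of Raposo [Ra25], which builds on Biane [Bi98a]. In that method a law of large numbers (LLN) is encoded in the Young generating function. It is then converted into traces of Jucys–Murphy operators, including noncentral ones, by multiplying out transpositions one at a time.

We apply it to the two noncommuting pieces into which a product splits a Jucys–Murphy element. Either piece defines a reversible dynamics that moves one box of $\nu$. We show that its jump rates are asymptotically Kerov's transition and cotransition probabilities, multiplied by functions of the macroscopic position. Reversibility then forces $\sqrt{\mathbb P}$, viewed as a wave function of fermions, to be nearly a ground state in most windows. This holds even conditionally on everything to the left of the window, and so it determines the entropy.

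### 1.2. Previous work on the subject

- **Entropy and maximal dimension.** Besides [Bu12, Mk14], there is recent work on the largest dimension of an irreducible representation of $S_n$ [AE26] and on the entropy of the Young–Fibonacci Plancherel measure [Ev26]. These models have explicit weights.

- **Size of Littlewood–Richardson coefficients.** The largest coefficients are studied in [PPY19, PS26], and the estimates of [PPY19] hold up to factors $e^{O(\sqrt n)}$. Large deviation estimates on the scale $e^{N^2}$ are in [BGH22]. We identify the term of order $\sqrt n$ or $N$, but only for typical $\nu$.

- **Global asymptotics.** The LLN and asymptotic freeness for products are due to Biane [Bi98a, Bi01], Bufetov–Gorin [BG15] and Collins–Novak–Śniady [CNS18]. They are our only asymptotic input about the representations.

- **Local statistics.** Gorin [Go17] and Gorin–Petrov [GP19] conjectured sine statistics for $\nu$ in bounded windows, and Ahn [Ah20] studied the edge for products of many factors. Such statements cannot determine the entropy, because bounded windows do not detect constraints between distant parts of $\nu$. Example 3.5 shows that such constraints occur.

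- **Borrowed techniques.** Che and Landon [CL19] used a measure-preserving dynamics to study sums of random matrices. Our time averaging is the one from quantum ergodicity [Sh74]. The operator $D$ of Section 5 is modeled on Voiculescu's dual systems [Vo98], and a compactness argument like ours appears in [Oz10]. Section 6 uses relative entropy in the spirit of Yau [Ya91] and Marton [Ma86]. For the entropy of free fermions on a circle, compare [SFMP09].

### 1.3. Organization of the article

Sections 2 and 3 state the theorems and their applications. Section 4 introduces the operators and expands their mixed moments. Section 5 proves that the jump rates are ergodic. Section 6 proves the main theorems, and Section 7 proves the applications.

## 2. Main results

### 2.1. Preliminaries

We treat two cases together.

- **(S)** $V_j$ is a representation of $S_{n_j}$, with $n=n_1+n_2$ and $n_j/n\to p_j>0$. We set $V=\operatorname{Ind}_{S_{n_1}\times S_{n_2}}^{S_n}(V_1\otimes V_2)$ and $L=\sqrt n$.
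- **(U)** $V_j$ is a representation of $U(N)$. We set $V=V_1\otimes V_2$ and $L=N$.

Representations are unitary and may be reducible. Limits are taken as $L\to\infty$, and $\mathbb P$ denotes the measure of $V$.

We encode a partition or highest weight $\nu$ by the particle configuration $\mathcal L(\nu)=\{\nu_i-i\}\subset\mathbb Z$. Here $i\ge1$ in case (S) and $1\le i\le N$ in case (U).

**Definition 2.1.** A sequence of representations **satisfies a LLN** with density $\rho:\mathbb R\to[0,1]$ if its random component $\nu$ has the following properties.

1. For some constant $C$, with probability tending to one, $\nu$ has at most $CL$ rows and columns in case (S), and $\max_i|\nu_i|\le CL$ in case (U).
2. For every continuous compactly supported $\varphi$, we have $L^{-1}\sum_{x\in\mathcal L(\nu)}\varphi(x/L)\to\int\varphi\rho\,dt$ in probability.

Let $\nu^{+x}$ be obtained by moving a particle from $x-1$ to $x$, and $\nu^{-x}$ by moving one from $x$ to $x-1$. If the jump is impossible, the corresponding dimension is taken to be zero. Define probability measures $u_\nu,d_\nu$ on $\mathbb Z$ by
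$$\text{(S)}\quad u_\nu(x)=\frac{\dim\nu^{+x}}{(|\nu|+1)\dim\nu},\quad d_\nu(x)=\frac{\dim\nu^{-x}}{\dim\nu};\qquad\quad \text{(U)}\quad u_\nu(x)=\frac{\dim\nu^{+x}}{N\dim\nu},\quad d_\nu(x)=\frac{\dim\nu^{-x}}{N\dim\nu}.$$

Put $\Phi_\nu(z)=\prod_{p\in\mathcal L(\nu)}\frac{z-p}{z-p-1}$. In case (S) we restrict the product to $p\ge-M$ and divide it by $z+M$, for any large $M$. The dimension formulas give the standard expansions [Ke93, BG15]
$$\text{(S)}\quad\sum_x\frac{u_\nu(x)}{z-x}=\Phi_\nu,\quad \sum_x\frac{|\nu|\,d_\nu(x)}{z-x}=z-\frac1{\Phi_\nu};$$
$$\text{(U)}\quad\sum_x\frac{Nu_\nu(x)}{z-x}=\Phi_\nu-1,\quad\sum_x\frac{Nd_\nu(x)}{z-x}=1-\frac1{\Phi_\nu}.$$

Replace $z$ by $Lz$. Given property 1, property 2 is then equivalent to the convergence in probability of $\sum_xu_\nu(x)\delta_{x/L}$ to a deterministic **limit transition measure** $m^\uparrow$. Let $G$ be its Cauchy transform, and set $\Phi=G$ in case (S) and $\Phi=1+G$ in case (U). Then, almost everywhere,
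$$\rho(t)=-\tfrac1\pi\arg\Phi(t+i0).\tag{2.1}$$

The rescaled measures $d_\nu$ also converge, to a limit $m^\downarrow$. By Stieltjes inversion, the absolutely continuous parts of $m^\uparrow$ and $m^\downarrow$ have densities $\dot m^\uparrow=|\Phi|\sin(\pi\rho)/\pi$ and $\dot m^\downarrow=|\Phi|^{-1}\sin(\pi\rho)/\pi$. Therefore
$$\sqrt{\dot m^\uparrow\,\dot m^\downarrow}=\tfrac1\pi\sin(\pi\rho)\quad\text{almost everywhere.}\tag{2.2}$$

### 2.2. The entropy theorem

**Definition 2.2.** The pair $(V_1,V_2)$ is **admissible** if both factors satisfy a LLN, the supports of their limit transition measures $m_1,m_2$ each contain at least two points, and one of the supports contains at least three.

A one-point support corresponds to the empty limit shape, and a two-point support to a rectangle. In case (U) this is up to a power of the determinant. No regularity of $m_1,m_2$ is assumed.

For an admissible pair, $V$ satisfies a LLN and $m^\uparrow$ is the free convolution $m_1\boxplus m_2$ (Theorem 4.2). From now on $\rho$ is the density of $V$, which is computed from (2.1).

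**Theorem 2.3.** *If $(V_1,V_2)$ is admissible, then*
$$-\frac1L\log\mathbb P(\nu)\longrightarrow \mathcal H:=\int_{\mathbb R}h(\rho(t))\,dt\qquad\text{in probability.}$$

### 2.3. The coupling theorem

For $0\le k\le\ell$ and $\zeta=e^{2\pi i/\ell}$, define a probability measure on the $k$-subsets $\eta$ of a block of $\ell$ consecutive integers by
$$\mathsf S_{\ell,k}(\eta)=\ell^{-k}\prod_{x<y\in\eta}|\zeta^x-\zeta^y|^2 .$$
It is determinantal, and its kernel is the projection onto any $k$ consecutive Fourier modes.

Cut $\mathbb Z$ into the blocks $[j\ell,(j+1)\ell)$. Let $\rho_j$ be the mean of $\rho$ over $[j\ell/L,(j+1)\ell/L]$, and let $k_j=\lfloor\ell\rho_j\rfloor$. Let $\mathsf S$ be the law under which the blocks are independent with laws $\mathsf S_{\ell,k_j}$.

**Theorem 2.4.** *Let $(V_1,V_2)$ be admissible and let $\varepsilon>0$. For every sufficiently large $\ell$, and then all sufficiently large $L$, one can couple $\nu\sim\mathbb P$ and $\eta\sim\mathsf S$ so that $|\mathcal L(\nu)\,\triangle\,\eta|\le\varepsilon L$ with probability at least $1-\varepsilon$.*

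Thus the limit shape determines the law of the whole configuration, up to changes at $o(L)$ sites.

## 3. Applications

### 3.1. Littlewood–Richardson coefficients

For irreducible factors, Theorem 2.3 reads as follows.

**Corollary 3.1.** *If $(V_\lambda,V_\mu)$ is admissible, then with $\mathbb P$-probability tending to one,*
$$\text{(S)}\quad c^\nu_{\lambda\mu}=\binom n{n_1}\frac{\dim\lambda\,\dim\mu}{\dim\nu}\,e^{-\sqrt n(\mathcal H+o(1))},\qquad\text{(U)}\quad c^\nu_{\lambda\mu}=\frac{\dim\lambda\,\dim\mu}{\dim\nu}\,e^{-N(\mathcal H+o(1))}.$$

**Example 3.2.** For the tensor square of the representation of $U(N)$ with highest weight $(N-1,\dots,1,0)$,
$$\mathcal H=\int_{-\sqrt2}^{\sqrt2}h\Big(\tfrac1\pi\arctan\big(2\sqrt{2-v^2}\big)\Big)\,dv.$$

### 3.2. Kostka numbers

**Corollary 3.3.** *Let $\mu\vdash n$ have $O(\sqrt n)$ rows and columns, and suppose that $n^{-1/2}\sum_{i:\mu_i>0}\delta_{\mu_i/\sqrt n}\to\varpi$ weakly. Define $\rho$ by (2.1) from the measure with $R$-transform $\int\frac{tz}{1-tz}\,\varpi(dt)$. Let $\nu$ be the RSK shape of a uniformly random word of content $\mu$. Then, with probability tending to one,*
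$$K_{\nu\mu}=\frac{n!}{\dim\nu\,\prod_i\mu_i!}\,\exp\Big(-\sqrt n\int h(\rho)\,dt+o(\sqrt n)\Big).$$

### 3.3. Two boundary examples

**Example 3.4.** The regular representation of $S_n$ is an outer product of two regular representations. We recover Bufetov's theorem, with the Vershik–Kerov constant in the form
$$\mathcal H=\frac{16}{\pi^2}\sum_{r\ge1}\frac{\log(2\pi r)}{4r^2-1}=1.877\ldots$$

**Example 3.5.** The conclusion of Theorem 2.3 is false for the outer product of two $k\times k$ squares. There the first $k$ rows of $\nu$ determine all the others.

## 4. Expansion of colored operators

We first discard the components of $V_1,V_2$ that violate the bound in Definition 2.1. The new product has a measure $\mathbb P'$ with $\mathbb P=(1-\epsilon)\mathbb P'+\epsilon\mathbb P''$ and $\epsilon\to0$. We have $\mathbb P\ge(1-\epsilon)\mathbb P'$, and the set $\{\mathbb P>2\mathbb P'\}$ has $\mathbb P$-measure at most $2\epsilon$. It therefore suffices to prove both theorems for $\mathbb P'$.

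From now on the pair is admissible and all components of $V_1,V_2$ obey the bound. The components of $V$ then obey it with constant $2C$.

### 4.1. The operators

In each case we define an *up picture* and a *down picture*. A picture consists of a representation $W$ and self-adjoint equivariant operators $a,s$ on it. We write $\tau$ for the normalized trace on $W$, and $\|T\|_2^2=\tau(T^*T)$.

- **(S,↑)** Write $*=n+1$, $I_1=\{1,\dots,n_1\}$ and $I_2=\{n_1+1,\dots,n\}$. Let
$$W=\mathbb C[S_{n+1}]\otimes_{S_n}V=\mathbb C[S_{n+1}]\otimes_{S_{n_1}\times S_{n_2}}(V_1\otimes V_2).$$
In the second description, let $a$ and $b$ multiply the first factor on the right by $L^{-1}\sum_{i\in I_1}(i\,*)$ and $L^{-1}\sum_{i\in I_2}(i\,*)$. Put $s=a+b$.

- **(S,↓)** Let $W=V$, restricted to $S_{n-1}$. The induced representation $V$ is an orthogonal sum of subspaces indexed by the sets $gI_1$, $g\in S_n$. Let $\Pi_i$ project onto those whose index contains $i$. Put $a=\Pi_n$ and $s=L^{-1}\sum_{i<n}(i\,n)$.

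- **(U,↑)** Let $W=V\otimes\mathbb C^N$. Let $E^{(1)}_{ij},E^{(2)}_{ij}$ be the generators of $\mathfrak{gl}_N$ acting on $V_1,V_2$, and let $e_{ij}$ be the matrix units. Put $a=N^{-1}\sum E^{(1)}_{ij}\otimes e_{ji}$, $b=N^{-1}\sum E^{(2)}_{ij}\otimes e_{ji}$ and $s=a+b$.

- **(U,↓)** Let $W=V\otimes(\mathbb C^N)^*$. Put $a=N^{-1}\sum E^{(1)}_{ij}\otimes e_{ij}$, $b=N^{-1}\sum E^{(2)}_{ij}\otimes e_{ij}-1$ and $s=a+b$.

The isotypic projection $P_\nu$ of $V$ acts on each $W$. Let $P_{\nu,x}$ project onto the part of $P_\nu W$ of type $\nu^{+x}$ in an up picture, and of type $\nu^{-x}$ in a down picture. The branching rules and the eigenvalues of the Jucys–Murphy and Casimir elements give
$$s=\sum_{\nu,x}\frac xLP_{\nu,x},\qquad\tau^\uparrow(P_{\nu,x})=\mathbb P(\nu)u_\nu(x),\qquad\tau^\downarrow(P_{\nu,x})=\mathbb P(\nu)d_\nu(x).\tag{4.1}$$
The same description, applied to $V_1$ and $V_2$, shows that $\|a\|$ and $\|b\|$ stay bounded.

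The two pictures of case (S) are related as follows. An equivariant operator $T$ of (S,↑) is determined by
$$T(e\otimes v)=e\otimes T^\circ v+L^{-1}\sum_{j\le n}(j\,*)\otimes T_jv .$$
Here $T^\circ$ commutes with $S_n$, and $T_{g(j)}=gT_jg^{-1}$ for $g\in S_n$. Put $\widehat T=T_n$. By Frobenius reciprocity, $T\mapsto(T^\circ,\widehat T)$ is a bijection onto $\operatorname{End}_{S_n}V\oplus\operatorname{End}_{S_{n-1}}V$. The normalized trace of an equivariant operator can be computed on $e\otimes V$, so
$$\|T\|_2^2=\|T^\circ\|_2^2+\|\widehat T\|_2^2.\tag{4.2}$$
This map commutes with left and right multiplication by $P_\nu$. It sends $1$, $s$, $a$ to $(1,0)$, $(0,1)$, $(0,\Pi_n)$.

Call $(\nu,x,y)$ a **move** if $x\ne y$ and its endpoint $\nu'=(\nu^{+x})^{-y}$ exists. Then $|x-y|\ge2$, so the two jumps commute and $(\nu')^{-x}=\nu^{-y}$.

**Lemma 4.1.** *The number $Q(\nu,\nu')=\|P_{\nu'}aP_\nu\|_2^2$ is symmetric in $\nu,\nu'$ and is the same in both pictures. If a function $\chi$ vanishes at $x/L$, then*
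$$\tau^\uparrow\big(P_{\nu,x}\,a\chi(s)a\big)=\sum Q(\nu,\nu')\chi(y/L),\qquad\tau^\downarrow\big(P_{\nu',x}\,a\chi(s)a\big)=\sum Q(\nu,\nu')\chi(y/L).\tag{4.3}$$
*The first sum is over moves with given $(\nu,x)$, and the second over moves with given $(\nu',x)$. Moreover, every move satisfies*
$$u_\nu(x)\,d_{\nu'}(x)=\frac1{L^2}\cdot\frac{(x-y)^2}{(x-y)^2-1}.\tag{4.4}$$

*Proof.* Symmetry holds because $a=a^*$. In case (S) the pictures agree by (4.2). In case (U) both give $N^{-3}\sum_{ij}\|P_{\nu'}E^{(1)}_{ij}P_\nu\|_2^2$.

By equivariance, $P_{\nu',y}aP_{\nu,x}$ vanishes in an up picture unless $\nu^{+x}=(\nu')^{+y}$. For $\nu\ne\nu'$ at most one pair $(x,y)$ has this property. This gives the first formula in (4.3), and the second is proved in the same way.

For (4.4), use the Frobenius or Weyl formula for the ratio $\dim\nu^{+x}\dim\nu^{-y}/(\dim\nu\dim\nu')$. Every particle factor cancels except the distance between the two moving particles. That distance is $|x-y|$ in both terms of the numerator and $|x-y\pm1|$ in the denominator. In case (S) the sizes contribute the further factor $(n+1)!\,(n-1)!/n!^2=(n+1)/n$. ∎

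### 4.2. Mixed moments

Let $M$ be the normalized character of a representation of $S_n$, and let $|\sigma|$ be the least number of transpositions with product $\sigma$. The **Young generating function** is the exponential generating series of the numbers $n^{|\sigma|/2}M(\sigma)$, with $x_k$ marking cycles of length $k$.

We use the following result [Ra25, Theorem 2.15 and Section 5]; see also [Bi01]. Suppose that all components have $O(\sqrt n)$ rows and columns. Then a LLN holds on the scale $\sqrt n$ if and only if the logarithm of this series converges coefficientwise to a linear function $\sum c_kx_k$. Equivalently,
$$n^{|\sigma|/2}M(\sigma)\to\prod_{\text{cycles of }\sigma}c_{\text{length}}\qquad\text{for every fixed }\sigma.\tag{4.5}$$
In that case the limit transition measure is centered, and $c_k$ is its $(k+1)$st free cumulant.

The next theorem is essentially known [Bi98a, CNS18]. We derive the form we need, which allows reducible factors.

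**Theorem 4.2.** *The product $V$ satisfies a LLN. In the pictures (S,↑), (U,↑) and (U,↓), the mixed moments of $a,b$ converge to those of a free pair of bounded self-adjoint elements. Neither element is scalar, and one has at least three points in its spectrum. In the up pictures their laws are $m_1$ and $m_2$.*

*Proof.* **Case (S).** Let $M_j$ and $c^{(j)}_k$ belong to $V_j$, and put $r^{(j)}_k=p_j^{(k+1)/2}c_k^{(j)}$. This is the $(k+1)$st free cumulant of $m_j$. The induced character is
$$M(\sigma)=\sum\frac{(n_1)_{k_1}(n_2)_{k_2}}{(n)_{k_1+k_2}}\,M_1(\sigma_1)M_2(\sigma_2).$$
The sum distributes the nontrivial cycles of $\sigma$ between $\sigma_1$ and $\sigma_2$, the number $k_j$ is the size of the support of $\sigma_j$, and $(n)_k$ is a falling factorial. Hence (4.5) holds for $V$ with $c_k=r_k^{(1)}+r_k^{(2)}$, which is the LLN.

Write $a_1=a$ and $a_2=b$. Extend $M_1\otimes M_2$ by zero outside $S_{n_1}\times S_{n_2}$. Then
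$$\tau(a_{\epsilon_1}\cdots a_{\epsilon_k})=n^{-k/2}\sum_{i_t\in I_{\epsilon_t}}(M_1\otimes M_2)(\sigma),\qquad\sigma=(i_1\,*)\cdots(i_k\,*).$$
Following [Ra25, Section 4], we multiply in one transposition $(i\,*)$ at a time. The step is an *addition* if the letter $i$ is new, a *splitting* if $i$ lies in the current cycle of $*$, and a *merging* otherwise.

Suppose there are $q$ additions, $q'$ splittings and $q''$ mergings. Then $k=q+q'+q''$ and $|\sigma|=q-q'+q''$. A given pattern of coincidences among the letters therefore contributes $O(n^{q-(k+|\sigma|)/2})=O(n^{-q''})$.

Without mergings, the cycle of $*$ behaves as a stack. An addition pushes a letter. A splitting removes the top $l\ge1$ letters, which form a finished cycle. Group each splitting with the $l$ additions that it removes. The patterns for which $\sigma$ fixes $*$ then correspond bijectively to the noncrossing partitions of $\{1,\dots,k\}$ without singletons.

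We have $\sigma\in S_{n_1}\times S_{n_2}$ exactly when $\epsilon$ is constant on each block. By (4.5), a block of size $l+1$ and color $j$ contributes $r_l^{(j)}$ in the limit. This is the moment–cumulant formula for a free pair with laws $m_1,m_2$.

**Case (U).** Theorems 1.3 and 1.4 of [CNS18], with $\hbar_N=1/N$, state the following for irreducible factors. If the moments of $a$ and of $b$ converge in (U,↓), then $a$ and $b$ are asymptotically free, and the moments of the rescaled $d_\nu$ converge in probability to constants.

This holds for every deterministic sequence, so it extends to reducible factors by conditioning on their random components. To obtain (U,↑), apply it to the dual representations and transpose. Finally, the expansions in Section 2.1 show that either limit measure of $V_j$ has a $k$-point support exactly when its function $\Phi$ is rational of degree $k$. Hence admissibility gives the spectral condition in both pictures. ∎

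## 5. Ergodicity of the jump rates

In any picture put $\operatorname{diag}T=\sum_\nu P_\nu TP_\nu$. This is a contraction for $\|\cdot\|_2$. Call a sequence of equivariant operators $T$ **ergodic** if for every $\varepsilon>0$ there is a polynomial $g_\varepsilon$ with
$$\limsup\|\operatorname{diag}T-g_\varepsilon(s)\|_2\le\varepsilon.$$
As $\varepsilon\to0$, the $g_\varepsilon$ then converge in $L^2(m^\uparrow)$ or $L^2(m^\downarrow)$, according to the picture. We call their limit the **profile** of $T$. If $0\le T\le C$, testing against functions of $s$ shows that the profile takes values in $[0,C]$.

**Theorem 5.1.** *For every continuous $\chi\ge0$, the operator $a\chi(s)a$ is ergodic in both pictures. There is an open set $O$, independent of $\chi$ and equal to $\{0<\rho<1\}$ up to a null set, with the following property. If $\chi$ does not vanish identically on $O$, then the profile in the up picture is positive almost everywhere on $O$.*

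### 5.1. The limiting free pair

In this subsection $a,b$ denote a free pair as in Theorem 4.2. They generate a tracial von Neumann algebra $(\mathcal M,\tau)$. Put
$$s=a+b,\qquad R_z=(z-s)^{-1},\qquad G(z)=\tau(R_z),\qquad F=1/G,$$
and define $F_a,F_b$ in the same way from $a,b$. We use three known facts.

**(F1)** There are holomorphic maps $\omega_1,\omega_2:\mathbb C^+\to\mathbb C^+$ such that the conditional expectations of $R_z$ given $a$ and given $b$ are $(\omega_1-a)^{-1}$ and $(\omega_2-b)^{-1}$. They satisfy $F=F_a(\omega_1)=F_b(\omega_2)=\omega_1+\omega_2-z$ [Bi98b]. We extend them to $\mathbb C^-$ by conjugation.

**(F2)** There is an open set $O\subset\mathbb R$ across which $\omega_1,\omega_2$ continue analytically from above, with values in $\mathbb C^+$. The law of $s$ is carried by $O$ together with its atoms [Be08, Theorems 3.3 and 4.1]. Its density on $O$ is continuous and positive.

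**(F3)** Each atom of $s$ is a sum of an atom of $a$ and an atom of $b$, and its mass is the sum of their masses minus one [BV98]. Comparing traces, its spectral projection $e$ is the infimum of the two eigenprojections. Hence $e\mathcal M=\mathbb Ce$.

Let $\mathcal M$ act on $L^2(\mathcal M)$ from the left, and let $\mathsf p$ project onto the vector $1$. Let $D$ project onto the closed span of the alternating centered words whose last letter is a function of $b$. The range of $D$ is invariant under $a$, and the range of $D+\mathsf p$ is invariant under $b$. Therefore
$$D1=0,\qquad[D,a]=0,\qquad[D,b]=[D,s]=b\,\mathsf p-\mathsf p\,b.\tag{5.1}$$

Let $\kappa$ be the positive measure on $\mathbb R^2$ with $\int f(x)g(y)\,d\kappa=\tau(f(s)\,a\,g(s)\,a)$. It describes where the moving box travels. The next lemma is the place where two rectangles must be excluded.

**Lemma 5.2.** *The measure $\kappa$ has a strictly positive density on the open set $\mathcal U=\{(x,y)\in O^2:F(x)\ne F(y)\}$, which has full Lebesgue measure in $O^2$.*

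*Proof.* The last assertion holds because $F$ is analytic across $O$ and nonconstant.

Write $\Delta f=f(z)-f(w)$ and $T=R_zaR_w$. Expand the identity $\langle[D,T]1,1\rangle=0$ using (5.1) and $[D,R_z]=R_z[D,s]R_z$. The result is
$$\tau(Tb)\,\Delta G=\tau(T)\,\Delta\tau(bR).$$
By (F1), $\tau(aR_z)=\omega_1G-1$ and $\tau(bR_z)=\omega_2G-1$. Also $(z-w)\tau(T)=-\Delta\tau(aR)$. Hence
$$(z-w)\,\tau(R_zaR_wb)=-\frac{\Delta(\omega_1G)\,\Delta(\omega_2G)}{\Delta G}=J(z,w)-\Delta(\omega_1\omega_2G),\qquad J=\frac{\Delta\omega_1\,\Delta\omega_2}{\Delta F}.$$

Since $b=s-a$, the function $\tau(R_zaR_wb)$ is the double Cauchy transform of a measure that equals $-\kappa$ off the diagonal. It extends continuously to $\mathcal U$ from all four sides. The term $\Delta(\omega_1\omega_2G)$ cancels in the Stieltjes inversion formula. So the density of $\kappa$ on $\mathcal U$ is
$$\frac{\operatorname{Re}\big[J(x+i0,y+i0)-J(x+i0,y-i0)\big]}{2\pi^2(x-y)}.\tag{5.2}$$

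For a function $f$ with values in $\mathbb C^+$ at $x$ and $y$, put
$$\theta(f)=\frac{|f(x)-f(y)|^2}{\operatorname{Im}f(x)\operatorname{Im}f(y)}.$$
Conjugating $f(y)$ in the numerator adds $4$ to this quantity. Set
$$A=\theta(\omega_1),\quad A'=\theta(\omega_2-\mathrm{id}),\quad B=\theta(\omega_2),\quad B'=\theta(\omega_1-\mathrm{id}),\quad Z=\theta(F).$$
Then $A,B,Z>0$ on $\mathcal U$.

We have $J/(z-w)=P/(P-P')$, where $P=\Delta\omega_1\Delta\omega_2$ and $P'=\Delta(\omega_1-\mathrm{id})\,\Delta(\omega_2-\mathrm{id})$. Moreover
$$\operatorname{Re}\frac P{P-P'}=\frac12+\frac{|P|^2-|P'|^2}{2|P-P'|^2}.$$
Thus (5.2) is a positive multiple of
$$\frac{AB-A'B'}Z-\frac{(A+4)(B+4)-(A'+4)(B'+4)}{Z+4}.$$
It remains to prove that
$$(A-A')Z+(B-B')Z<AB-A'B'.\tag{5.3}$$

By symmetry we may assume that $a$ has at least three points in its spectrum. The maps $F_a-\mathrm{id}$ and $F_b-\mathrm{id}$ preserve $\mathbb C^+$. They send $\omega_1$ to $\omega_2-\mathrm{id}$ and $\omega_2$ to $\omega_1-\mathrm{id}$, respectively. The first is not a Möbius map. The Schwarz–Pick lemma therefore gives $A'<A$ and $B'\le B$.

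Let $g_j=(\operatorname{Im}\omega_j(x)\operatorname{Im}\omega_j(y))^{1/2}$ and $\gamma=g_1/(g_1+g_2)$. By Cauchy–Schwarz, $\operatorname{Im}F(x)\operatorname{Im}F(y)\ge(g_1+g_2)^2$. The triangle inequality for $F=\omega_1+(\omega_2-\mathrm{id})$ then gives $\sqrt Z\le\gamma\sqrt A+(1-\gamma)\sqrt{A'}$. In the same way $\sqrt Z\le(1-\gamma)\sqrt B+\gamma\sqrt{B'}$. By convexity,
$$Z\le\gamma A+(1-\gamma)A',\qquad Z\le(1-\gamma)B+\gamma B'.$$

The second inequality is strict. If $B\ne B'$, this follows from strict convexity. If $B=B'$, it is the Schwarz–Pick lemma for $F_b$, which is not a Möbius map because $b$ is not scalar.

Multiply the first inequality by $B-B'$ and the second by $A-A'$, and add. The right sides sum to $AB-A'B'$, which proves (5.3). ∎

Write $\mathbb E[\,\cdot\,|s]$ for the conditional expectation onto functions of $s$. Lemma 5.2 implies that
$$\mathbb E[a\chi(s)a\,|\,s]>0\ \text{ a.e. on }O\tag{5.4}$$
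for every continuous $\chi\ge0$ that does not vanish identically on $O$.

**Lemma 5.3.** *Every $T\in\mathcal M$ that commutes with $s$ is a function of $s$.*

*Proof.* We may assume that $\mathbb E[T|s]=0$, and we must show that $T=0$. By (F2) and (F3) it suffices to treat $T=eT$, where $e=1_I(s)$ and $I\subset O$ is a compact interval.

Choose a nonzero continuous $\chi\ge0$ supported in $O\setminus I$. Put
$$\xi_t=e^{its}\,e\,b\,\chi(s),\qquad\eta_t=e^{its}T,\qquad f(t)=\langle[D,T]\xi_t,\eta_t\rangle.$$

We claim that $f(t)\to0$ as $|t|\to\infty$. By the Riemann–Lebesgue lemma, $\xi_t\to0$ weakly. If $T'$ is a polynomial in $a,b$, then $[D,T']$ has finite rank by (5.1), so $\langle[D,T']\xi_t,\eta_t\rangle\to0$. The claim follows from the uniform bound
$$|\langle[D,T-T']\xi_t,\eta_t\rangle|\le2\,\|T-T'\|_2\,\|\xi_0\|\,\|\eta_0\|,$$
in which the last two norms are operator norms.

Since $T$ commutes with $s$, we have $f'(t)=i\langle[[D,s],T]\xi_t,\eta_t\rangle$. Expand this into four terms by (5.1). We have $\langle\xi_t,1\rangle=\langle T\xi_t,1\rangle=0$ because $\chi(s)e=0$, and $\langle1,\eta_t\rangle=0$ because $\mathbb E[T|s]=0$. Only one term remains:
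$$f'(t)=i\,\tau\big(e^{its}e\,b\chi(s)b\big)\,\overline{\tau\big(e^{its}TT^*\big)}.$$
Both letters $b$ may be replaced by $a$, again because $\chi(s)e=0$.

Let $\dot m$ be the density of $s$ on $I$. Integrating over $t$ and using Plancherel's theorem, we obtain
$$\int_I\mathbb E[a\chi(s)a|s]\;\mathbb E[TT^*|s]\;\dot m^2\,dx=0 .$$
By (5.4), $\mathbb E[TT^*|s]=0$. Hence $T=0$. ∎

### 5.2. Proof of Theorem 5.1

**The three free pictures.** Let $T$ be a polynomial in $a,b$. Equivariance gives $P_{\nu,x}TP_{\nu,y}=0$ for $x\ne y$. So $\operatorname{diag}T$ is unchanged when $T$ is conjugated by $e^{irs}$. For every polynomial $g$ and every $t>0$ it follows that
$$\|\operatorname{diag}T-g(s)\|_2\le\Big\|\frac1t\int_0^te^{irs}Te^{-irs}\,dr-g(s)\Big\|_2 .$$

The operator norms are bounded, so by Theorem 4.2 the right side converges to the same expression in $\mathcal M$. Now let $t\to\infty$. By the mean ergodic theorem and Lemma 5.3, that expression tends to $\|\mathbb E[T|s]-g(s)\|_2$. Thus $T$ is ergodic with profile $\mathbb E[T|s]$.

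Uniform approximation of $\chi$ by polynomials extends this to $T=a\chi(s)a$. Take $O$ from (F2) for the up picture. It equals $\{\dot m^\uparrow>0\}=\{0<\rho<1\}$ up to a null set, and the required positivity is (5.4).

**The picture (S,↓).** Write $\Pi=\Pi_n$ and $Y=L^{-1}\sum_{i<n}(i\,n)$, and reserve the letters $a,b,s$ for (S,↑). It suffices to prove that each $\Pi Y^r\Pi$ is ergodic. Below, $o(1)$ refers to $\|\cdot\|_2$.

The relation $(i\,*)(j\,*)=(j\,*)(i\,j)$ for $i\ne j$ gives
$$\begin{aligned}(sT)^\circ&=\frac1n\sum_iT_i,&\widehat{sT}&=T^\circ+\widehat TY,\\ (aT)^\circ&=\frac1n\sum_i\Pi_iT_i,&\widehat{aT}&=\Pi T^\circ+\frac1L\sum_{i<n}\Pi_i\widehat T\,(i\,n).\end{aligned}\tag{5.5}$$

For a polynomial $g$ we have $g(s)^\circ=\sum_\nu P_\nu\sum_xu_\nu(x)g(x/L)$. This converges to a scalar by the LLN. Every polynomial $T$ in $a,b$ is ergodic and satisfies $T^\circ=(\operatorname{diag}T)^\circ$. So (4.2) shows that $T^\circ$ converges to a scalar as well. By (5.5) and induction on the degree, $\widehat{g(s)}=\tilde g(Y)+o(1)$ for some polynomial $\tilde g$.

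Let $\mathcal A$ be the linear space of sequences $Z\in\operatorname{End}_{S_{n-1}}V$ such that $Z=\widehat T+o(1)$ for some fixed polynomial $T$ in $a,b$. By (4.2) and the preceding paragraph, every element of $\mathcal A$ is ergodic. Also $1,\Pi\in\mathcal A$.

Let $Z\in\mathcal A$, and put $Z_i=(i\,n)Z(i\,n)$ for $i<n$ and $Z_n=Z$. After subtracting a constant, the corresponding $T$ is within $o(1)$ of the operator with data $(0,Z)$. Multiplication by $a$ or $s$ preserves errors $o(1)$. Hence (5.5) gives two conclusions:

- $ZY$ and $L^{-1}\sum_{i<n}\Pi_iZ\,(i\,n)$ belong to $\mathcal A$;
- $n^{-1}\sum_iZ_i$ and $n^{-1}\sum_i\Pi_iZ_i$ converge to scalars.

In particular $Y^r$ and $\Pi Y^r$ belong to $\mathcal A$.

The projections $\Pi_i$ commute with each other. For $i<n$ they satisfy $\Pi_i(i\,n)=(i\,n)\Pi$ and $[\Pi_i,Y]=L^{-1}(\Pi_i-\Pi)(i\,n)$. Therefore
$$\frac1L\sum_{i<n}\Pi_i\,\Pi Y^r(i\,n)=\Pi Y^{r+1}\Pi+\sum_{k=0}^{r-1}\Pi Y^k\cdot\frac1n\sum_i(\Pi_i-\Pi)Y_i^{\,r-1-k}.$$
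The left side lies in $\mathcal A$. Each average on the right has the form $c-c'\Pi+o(1)$ with constants $c,c'$. Induction on $r$ now gives $\Pi Y^r\Pi\in\mathcal A$ for all $r$. ∎

## 6. Entropy: Proof of Theorems 2.3 and 2.4

### 6.1. A lower bound for the hopping amplitude

For $\ell\ge1$ and $x\in\mathbb Z$ define
$$\mathfrak a_\ell(x)=\sum_\xi\sqrt{\mathbb P(\xi)\,\mathbb P(\xi^{+x})}\in[0,1].$$
The sum is over configurations $\xi$ on the half-line $(-\infty,x+\ell]$ in which the jump from $x-1$ to $x$ is possible. Here $\mathbb P(\xi)$ is the marginal probability.

**Proposition 6.1.** *For each fixed $\ell$,*
$$\liminf\frac1L\sum_x\mathfrak a_\ell(x)\ge\frac1\pi\int\sin(\pi\rho)\,dt.$$

*Proof.* Let $t_+=\sup O$ and $\varepsilon>0$. Choose a nonzero continuous $\chi\ge0$ with compact support in $O\cap(t_+-\varepsilon,t_+)$. Choose a continuous $0\le\varphi\le1$ that equals one to the left of $t_+-2\varepsilon$ and zero to the right of $t_+-\varepsilon$.

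Give each move the weight $w=Q(\nu,\nu')\chi(y/L)$. Where the denominators are nonzero, put
$$\alpha(\nu,x)=\frac{\tau^\uparrow(P_{\nu,x}\,a\chi(s)a)}{\mathbb P(\nu)u_\nu(x)},\qquad\beta(\nu',x)=\frac{\tau^\downarrow(P_{\nu',x}\,a\chi(s)a)}{\mathbb P(\nu')d_{\nu'}(x)}.$$

Fix $x$ with $\varphi(x/L)>0$, and fix $\xi$. Consider the moves $(\nu,x,y)$ of positive weight for which $\nu$ restricts to $\xi$. They all satisfy $y-x\ge cL$ for a constant $c>0$. For large $L$, their endpoints $\nu'$ therefore restrict to $\xi^{+x}$. Summing over these moves, (4.3) gives
$$\sum\frac w{u_\nu(x)\,\alpha}\le\mathbb P(\xi),\qquad\sum\frac w{d_{\nu'}(x)\,\beta}\le\mathbb P(\xi^{+x}).$$
Apply Cauchy–Schwarz and (4.4), and sum over $\xi$ and $x$. We obtain
$$\frac1L\sum_x\mathfrak a_\ell(x)\ge(1-o(1))\sum_{\text{moves with }w>0}\frac{w\,\varphi(x/L)}{\sqrt{\alpha\beta}}.\tag{6.1}$$

Let $\alpha_\infty,\beta_\infty$ be the profiles of $a\chi(s)a$ in the up and down pictures. Bessel's inequality gives
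$$\sum_{\nu,x}\mathbb P(\nu)u_\nu(x)\,|\alpha(\nu,x)-g(x/L)|^2\le\|\operatorname{diag}(a\chi(s)a)-g(s)\|_2^2,$$
and the same holds for $\beta$.

Let $\psi$ be continuous and zero on $\operatorname{supp}\chi$. By Theorem 5.1 and (4.3), $\sum w\,\psi(x/L)$ converges both to $\int\psi\alpha_\infty\,dm^\uparrow$ and to $\int\psi\beta_\infty\,dm^\downarrow$. So off $\operatorname{supp}\chi$ we may define the measure
$$q=\alpha_\infty m^\uparrow=\beta_\infty m^\downarrow .$$
The same $L^2$ approximation gives $\sum w\psi\alpha\to\int\psi\alpha_\infty\,dq$ and $\sum w\psi\beta\to\int\psi\beta_\infty\,dq$.

For positive continuous functions $f,g$ of $x/L$, the arithmetic–geometric mean inequality gives
$$\frac1{\sqrt{\alpha\beta}}\ge\frac1{\sqrt{fg}}\Big(2-\frac\alpha{2f}-\frac\beta{2g}\Big).$$
Insert this in (6.1) and pass to the limit. Then let $f,g\ge\delta$ tend boundedly and $q$-almost everywhere to $\alpha_\infty+\delta$ and $\beta_\infty+\delta$. The lower limit in (6.1) is thus at least
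$$\int\frac{\varphi\,dq}{\sqrt{(\alpha_\infty+\delta)(\beta_\infty+\delta)}}.$$

By Theorem 5.1, the density $\alpha_\infty\dot m^\uparrow=\beta_\infty\dot m^\downarrow$ of $q$ is positive almost everywhere on $O\cap\{\varphi>0\}$. Letting $\delta\to0$ gives the lower bound $\int_O\varphi\sqrt{\dot m^\uparrow\dot m^\downarrow}\,dt$. Now use (2.2) and let $\varepsilon\to0$. ∎

### 6.2. Relative entropy

Fix $\ell\ge27$ and put $\delta=\ell^{-1/3}$. From now on, constants $C$ do not depend on $\ell$ or $L$.

Choose $R$ so large that $\mathbb P$ and $\mathsf S$ are deterministic and equal outside $[-RL/2,RL/2]$ for all large $L$. Keep only the blocks that meet $[-RL,RL]$. They contain $M=O(L)$ sites. Let $\mathsf R$ be obtained from $\mathsf S$ by flipping each of these sites independently with probability $\delta$. We write $\mathrm{KL}$ for relative entropy.

**Proposition 6.2.** $\ \limsup L^{-1}\mathrm{KL}(\mathbb P\,\|\,\mathsf R)\le C\delta\log(1/\delta)$.

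*Proof.* Let $p_j$ be the conditional law of block $j$ given everything to its left. Regard $\Psi=\sqrt{p_j}$ as a unit vector in the fermionic Fock space $\bigwedge\mathbb C^\ell$, with annihilation operators $c_x$.

For $r\in\mathbb Z/\ell$, let $\mathcal N_r$ be the occupation operator of the $r$th Fourier mode. Put $n_r=\langle\mathcal N_r\Psi,\Psi\rangle\in[0,1]$. Then $\sum_rn_r$ is the conditional mean number of particles in the block, and
$$\sum_rn_r\cos\frac{2\pi r}\ell=\sum_{x\in\mathbb Z/\ell}\operatorname{Re}\langle c_x^*c_{x-1}\Psi,\Psi\rangle .$$

The term that wraps around the block is at least $-1$. Every other term equals $\sum_\eta\sqrt{p_j(\eta)p_j(\eta^{+x})}$, because a nearest-neighbor jump creates no sign. The expectation of this sum is the analogue of $\mathfrak a_\ell(x)$ for the half-line ending with block $j$. That half-line is shorter, so by Cauchy–Schwarz the expectation is at least $\mathfrak a_\ell(x)$.

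Let $S=\{r:-k_j/2<r\le k_j/2\}$ and $\epsilon_r=\cos(2\pi r/\ell)-\cos(\pi k_j/\ell)$. Then $\epsilon_r\ge0$ on $S$ and $\epsilon_r\le0$ off $S$. Define
$$\mathcal E_j=\sum_r\epsilon_r\,(1_S(r)-n_r)=\sum_r|\epsilon_r|\,|1_S(r)-n_r|,\qquad X_j=\sum_r|1_S(r)-n_r| .$$

Let $K_j$ be the number of particles in block $j$. We have $\sum_{r\in S}\cos(2\pi r/\ell)=\frac\ell\pi\sin(\pi\rho_j)+O(1)$. Hence
$$\mathbb E\,\mathcal E_j\le\frac\ell\pi\sin(\pi\rho_j)-\sum_{x\in\text{block }j}\mathfrak a_\ell(x)+\cos(\pi\rho_j)\,(\mathbb EK_j-\ell\rho_j)+C .$$

Sum over $j$ and divide by $L$. The step function with values $\rho_j$ converges to $\rho$ in $L^1$. By the LLN, the function $t\mapsto\mathbb P(\lfloor Lt\rfloor\in\mathcal L(\nu))$ converges to $\rho$ weakly-$*$ in $L^\infty$. So the third terms contribute $o(1)$. Proposition 6.1 handles the first two, and we get
$$\limsup L^{-1}\sum_j\mathbb E\,\mathcal E_j\le C/\ell=C\delta^3.$$
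At most $C\delta\ell$ modes have $|\epsilon_r|\le\delta^2$. Thus $X_j\le\delta^{-2}\mathcal E_j+C\delta\ell$, and
$$\limsup L^{-1}\sum_j\mathbb EX_j\le C\delta.\tag{6.2}$$

Let $\sigma$ be the density matrix, diagonal in the Fourier occupation basis, under which the $\mathcal N_r$ are independent and each differs from $1_S(r)$ with probability $\delta$. Let $\mathsf K$ be the projection onto the modes in $S$. By Wick's formula, the diagonal of $\sigma$ in the basis of configurations is determinantal with kernel $\delta+(1-2\delta)\mathsf K$. Expanding principal minors shows that this is the law $\mathsf R_j$ of block $j$ under $\mathsf R$.

Quantum relative entropy does not increase under a measurement [Li75]. Therefore
$$\mathrm{KL}(p_j\|\mathsf R_j)\le-\langle(\log\sigma)\Psi,\Psi\rangle\le X_j\log(1/\delta)+2\delta\ell .$$
The chain rule gives $\mathrm{KL}(\mathbb P\|\mathsf R)=\sum_j\mathbb E\,\mathrm{KL}(p_j\|\mathsf R_j)$, and (6.2) completes the proof. ∎

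### 6.3. Conclusion

We write $\operatorname{Ent}$ for Shannon entropy.

**Lemma 6.3.** *As $\ell\to\infty$, we have $\ell^{-1}\operatorname{Ent}(\mathsf S_{\ell,k})-h(k/\ell)\to0$ uniformly in $k$.*

*Proof.* Put $p=k/\ell$ and $s_r=\sin(\pi pr)/(\ell\sin(\pi r/\ell))$. Two sites at distance $r$ are both occupied with probability $p^2-s_r^2$. Hence
$$\ell^{-1}\operatorname{Ent}(\mathsf S_{\ell,k})=p\log\ell-\sum_{r=1}^{\ell-1}(p^2-s_r^2)\log|1-\zeta^r| .$$
We have $\sum_r\log|1-\zeta^r|=\log\ell$ and $\sum_rs_r^2=p-p^2$. So the right side equals
$$\sum_{r=1}^{\ell-1}s_r^2\,\log\big(2\ell\sin(\pi r/\ell)\big).$$
The summand is symmetric under $r\mapsto\ell-r$. For $r\le\ell/2$ it lies between $0$ and $\log(2\pi r)/(4r^2)$. Dominated convergence gives the result. ∎

The measure $\mathsf R$ is determinantal with a Hermitian kernel on $M$ sites. For such a measure, Pemantle and Peres [PP14] prove that every $f$ which is $1$-Lipschitz for the Hamming distance satisfies
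$$\mathsf R\big(|f-\mathbb E_{\mathsf R}f|>t\big)\le5\exp\Big(-\frac{t^2}{16(t+2M)}\Big).$$
Since $|f-\mathbb E_{\mathsf R}f|\le M$, this gives $\mathbb E_{\mathsf R}\exp\big((f-\mathbb E_{\mathsf R}f)^2/(96M)\big)\le6$. The variational inequality for relative entropy then yields
$$\mathbb E_{\mathbb P}(f-\mathbb E_{\mathsf R}f)^2\le96M\big(\mathrm{KL}(\mathbb P\|\mathsf R)+\log6\big).\tag{6.3}$$

*Proof of Theorem 2.4.* Combine (6.3), Proposition 6.2 and Kantorovich duality. For large $L$ they give a coupling of $\mathbb P$ and $\mathsf R$ with mean Hamming distance at most $CL\sqrt{\delta\log(1/\delta)}$. The flips couple $\mathsf R$ and $\mathsf S$ with mean distance $\delta M$. Take $\ell$ large and apply Markov's inequality. ∎

*Proof of Theorem 2.3.* Since $\mathbb E_{\mathbb P}(\log(\mathsf R/\mathbb P))_+\le\mathbb E_{\mathbb P}(\mathsf R/\mathbb P)\le1$, we have
$$\mathbb E_{\mathbb P}|\log\mathbb P-\log\mathsf R|\le\mathrm{KL}(\mathbb P\|\mathsf R)+2 .$$
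Changing one site changes $\mathsf R$ by a factor of at most $1/\delta$. So (6.3) applies to $f=-\log\mathsf R/\log(1/\delta)$. Together with Proposition 6.2, this gives
$$\limsup L^{-1}\,\mathbb E_{\mathbb P}\big|-\log\mathbb P(\nu)-\operatorname{Ent}(\mathsf R)\big|\le C\delta^{1/2}\log^{3/2}(1/\delta).$$

The entropies of $\mathsf R$ and $\mathsf S$ differ by at most the entropy of the flips, which is at most $CL\delta\log(1/\delta)$. Finally, $\operatorname{Ent}(\mathsf S)=\sum_j\operatorname{Ent}(\mathsf S_{\ell,k_j})$. Lemma 6.3 and the continuity of $h$ show that
$$\lim_{\ell\to\infty}\limsup_{L\to\infty}\big|L^{-1}\operatorname{Ent}(\mathsf S)-\mathcal H\big|=0.$$
Letting $\ell\to\infty$ proves the theorem. ∎

## 7. Proofs of applications

*Example 3.2.* Each factor has density $1/2$ on $[-1,1]$, so its function $\Phi$ satisfies $\Phi^2=(z+1)/(z-1)$. Adding $R$-transforms, we find for the product
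$$z=2\,\frac{\Phi^2+1}{\Phi^2-1}-\frac1{\Phi-1},\qquad\text{that is,}\qquad(2-z)\Phi^2-\Phi+z+1=0 .$$
At $z=\frac12+v$ with $|v|<\sqrt2$, formula (2.1) gives $\tan(\pi\rho)=2\sqrt{2-v^2}$. Elsewhere $\Phi$ is real, so $h(\rho)=0$. ∎

*Proof of Corollary 3.3.* The law of $\nu$ is the measure of the permutation module on words of content $\mu$, namely $\mathbb P(\nu)=K_{\nu\mu}\dim\nu\,\prod_i\mu_i!/n!$. Suppose that $\mu$ has at most $CL$ rows and columns. We first check the LLN.

The shape $\nu$ has at most $CL$ rows. Its first row is the length of the longest weakly increasing subsequence of the word. There are at most $2^{k+CL}$ weakly increasing words of length $k$. So the expected number of such subsequences of length $k$ is at most $2^{k+CL}(CL)^k/k!$. This tends to zero for $k=\lceil12CL\rceil$.

The normalized character at $\sigma$ is the probability that the word is constant on each cycle of $\sigma$. Let the nontrivial cycles have lengths $k_1,\dots,k_r$, with sum $K$. Summing over the letters assigned to them gives
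$$M(\sigma)=\frac1{(n)_K}\Big(\prod_{t=1}^r\sum_i\mu_i^{k_t}+O(L^{K+r-1})\Big).$$
Thus (4.5) holds with $c_k=\int t^k\,\varpi(dt)$, which gives the stated $R$-transform.

We have $c_1=1$, and $c_3\ge c_2^2$ by Cauchy–Schwarz. A centered two-point law of variance one has $c_3=c_2^2-1$. So the limit transition measure has at least three points in its support.

Now split $\mu$ into its odd-indexed and even-indexed parts. Each half has size $n/2+O(L)$ and satisfies the hypotheses of the corollary, so the preceding argument applies to it. The permutation module of $\mu$ is the outer product of the modules of the two halves. This pair is admissible, and Theorem 2.3 applies. ∎

*Example 3.4.* The regular representation satisfies a LLN with the semicircle transition measure [VK85, Ke93]. Hence $\rho(2\cos\vartheta)=\vartheta/\pi$. The formula follows from
$$\int_0^\pi2\sin^2(r\vartheta)\sin\vartheta\,d\vartheta=\frac{8r^2}{4r^2-1}.\qquad∎$$

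*Example 3.5.* Here $L=\sqrt2\,k$. The measure $m_1\boxplus m_2$ is the arcsine law on $[-\sqrt2,\sqrt2]$, so $\rho=1/2$ on this interval. Therefore $L\mathcal H=4k\,h(1/2)\ge k\log(2\pi)$.

On the other hand, every component has at most $2k$ rows and satisfies $\nu_i+\nu_{2k+1-i}=2k$ [Ok98]. There are thus at most $\binom{2k}k\le4^k$ components. It follows that $-\log\mathbb P(\nu)\le k\log4+o(k)$ with probability tending to one. Since $4<2\pi$, the formula fails. ∎
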